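\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\dH}{\operatorname{d}}

\begin{document}

\title{Sets without solutions to $xz=y^2$ in finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subset of a finite group $G$ in which $xz=y^2$ has only trivial solutions has density at most $\exp(-(\log|G|)^{1/6-o(1)})$. For Abelian $G$ we obtain the exponent $1/4-o(1)$, which improves the bound in Roth's theorem.
\end{abstract}

\maketitle

\section{Introduction}

Call a subset $A$ of a group $G$ \textbf{solution-free} if the only triples $(x,y,z)\in A^3$ with $xz=y^2$ are those with $x=y=z$. Bergelson, McCutcheon and Zhang \cite{BMZ} proved that solution-free subsets of finite groups have density $o(1)$, and Sanders \cite{San17} bounded the density by $(\log\log|G|)^{-\Omega(1)}$. The strongest estimate we know of is due to Jaber, Liu, Lovett, Ostuni and Sawhney.

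\begin{theorem}[{\cite[\S1.1]{JLLOS}}]
Suppose that $G$ is a finite group and $A\subset G$ is solution-free. Then $|A|\le|G|\exp(-\Omega((\log|G|)^{1/1200}))$.
\end{theorem}

Following an argument of Fox, they deduce this by applying their corners theorem in the large Abelian subgroup found by Pyber \cite{Pyb}. Our main result is the following.

\begin{theorem}\label{thm.main}
Suppose that $G$ is a finite group and $A\subset G$ is solution-free. Then
\[|A|\le|G|\exp(-(\log|G|)^{1/6-o(1)}).\]
\end{theorem}

In cyclic groups this is Roth's problem on three-term progressions. There Kelley and Meka \cite{KM} obtained the exponent $1/12$, Bloom and Sisask \cite{BS} raised it to $1/9$, and Raghavan \cite{Rag} to $1/6-o(1)$. Theorem \ref{thm.main} thus gives in every group the exponent previously known for cyclic groups. In Abelian groups we can go further.

\begin{theorem}\label{thm.ab}
Suppose that $G$ is a finite Abelian group and $A\subset G$ is solution-free. Then
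\[|A|\le|G|\exp(-(\log|G|)^{1/4-o(1)}).\]
In particular, a subset of $\{1,\dots,n\}$ without non-trivial three-term progressions has size at most $n\exp(-(\log n)^{1/4-o(1)})$.
\end{theorem}

By Behrend's construction \cite{Beh} neither exponent can exceed $1/2$. It is natural to expect $1/2$ in both theorems, and we do not prove this.

The left invariant equation $z=yx^{-1}y$ is easier to transfer to general groups, since one may pass to a coset of any subgroup. For that equation Sabatini \cite{Sab} shows that any exponent at most $1/2$ valid for Abelian groups is valid, up to $o(1)$, for all finite groups. Theorem \ref{thm.ab} therefore raises his exponent from $1/6-o(1)$ to $1/4-o(1)$.

For $xz=y^2$ we pass to cosets of normal subgroups instead. If $N\trianglelefteq G$ and $\phi(x):=x^g=g^{-1}xg$, then $(gx)(gz)=(gy)^2$ if and only if $\phi(x)z=\phi(y)y$. Most of our work goes into the Abelian case of this twisted equation, for which Pilatte \cite{Pil} proved a logarithmic bound when $1+\phi$ is invertible.

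\begin{theorem}\label{thm.tw}
Suppose that $N$ is a finite Abelian group, $\phi$ is an automorphism of $N$ of order $m$, and $A\subset N$ has density at least $e^{-L}$, where $L\ge2$. Suppose that every solution in $A$ to $\phi x+z=\phi y+y$ has $x=y=z$. Then for every $\kappa>0$,
\[\log|N|=O_\kappa(\min\{m,L\}L^{4+\kappa}).\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm.ab}]
Take $\phi$ to be the identity. For the integers, work in $\mathbb Z/(2n+1)\mathbb Z$.
\end{proof}

The argument begins as in \cite{KM} and then uses two further ideas. Proposition \ref{prop.ap} applies the sampling of Croot and Sisask \cite{CS} to a pair of measures that are extremal for an entropy functional. (Extremal pairs of a different kind appear in \cite{GGMT}.) Proposition \ref{prop.inc} repeatedly sifts and smooths, and produces a density increment by a factor $e^{\ell}$ at the cost of only $\ell L^{2+o(1)}$ new frequencies. Repeated sifting is also used, in a different way, in \cite{Rag}. Improvements to almost-periodicity and the Bogolyubov--Ruzsa lemma are the subject of the very recent preprints \cite{Fei,HKL}; see also \cite{PRS}. We have not compared Proposition \ref{prop.ap} with their results and claim no priority for its strength.

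In all we use $L^{3+o(1)}$ frequencies. Narrowing the Bohr sets costs a factor of $L$, the automorphism costs another, and the passage to general groups costs a third. Only this last step, in \S\ref{sec.main}, uses the classification of finite simple groups.

\section{Notation}

All sets are finite, and a \textbf{measure} is a probability mass function. Inequalities between measures are pointwise, and $\mu_B$ is the uniform measure on $B$. If $x\sim P$ and $y\sim Q$ are independent elements of a group, then $P*Q$, $Ps$ and $sQ$ denote the laws of $xy$, $xs$ and $sy$. On an Abelian group we put
\[T_\nu u(x):=\E_{y\sim\nu}u(x+y).\]
These operators commute, and $T_\nu T_{\nu'}=T_{\nu*\nu'}$.

Write $\KL(P\|Q):=\E_P\log(P/Q)$, which is convex in $Q$, and $\dH(P,Q):=\|\sqrt P-\sqrt Q\|_{\ell_2}$. We use the standard inequalities
\begin{equation}\label{eq.hel}
\tfrac14\|P-Q\|_{\ell_1}^2\le\dH(P,Q)^2\le\KL(P\|Q)
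\end{equation}
and
\begin{equation}\label{eq.dv}
\E_Pf\le\KL(P\|Q)+\log\E_Qe^f,
\end{equation}
with equality in the latter exactly when $P\propto Qe^f$. We also use Hoeffding's lemma: if $Z$ is the mean of $k$ independent $[0,1]$-valued variables then $\E e^{\lambda(Z-\E Z)}\le e^{\lambda^2/8k}$.

Throughout, $L$ is an integer which is sufficiently large in terms of $\kappa$ and of any other constants in play, and $R:=L^{10}$. This is no loss, since increasing $L$ weakens the hypothesis that a set has density at least $e^{-L}$.

\section{Sifting and almost-periodicity}

The first two lemmas are forms of the sifting and unbalancing arguments of \cite{KM}, in the graph setting of \cite{KLM}. For weighted and asymmetric sifting see also \cite{Rag,Bek}. In both lemmas $\beta,\rho_1,\rho_2$ are measures, $a_i(x,y)$ is a non-negative function on $\operatorname{supp}\rho_i\times\operatorname{supp}\beta$, and
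\[\Psi(x_1,x_2):=\E_{y\sim\beta}a_1(x_1,y)a_2(x_2,y).\]

\begin{lemma}[Sifting]\label{lem.sift}
Suppose that $a_i\le e^{M_i}$ and $\E_{y\sim\beta}a_i(x,y)\le e^{m_i}$ for all $x$, and that $\E_{\rho_1\times\rho_2}\Psi^k\ge e^{2kt}$ for some $k\in\mathbb N$ and $t>0$. Then there are measures
\[\nu_1\le3e^{k(M_1+m_2)}\rho_1\quad\text{and}\quad\nu_2\le3e^{k(M_2+m_1)}\rho_2\]
such that $(\nu_1\times\nu_2)\{\Psi<e^t\}\le3e^{-kt}$.
\end{lemma}

\begin{proof}
Given $\mathbf y=(y_1,\dots,y_k)$ put $Z_i:=\E_{x\sim\rho_i}\prod_ja_i(x,y_j)$ and $\nu_i(x):=\rho_i(x)\prod_ja_i(x,y_j)/Z_i$. Then $W:=\E\Psi^k=\E_{\beta^k}Z_1Z_2$. Draw $\mathbf y$ from the measure $\beta^kZ_1Z_2/W$. Since $W\ge1$ we have $\E Z_1^{-1}\le\E_{\beta^k}Z_2\le e^{km_2}$, and similarly $\E Z_2^{-1}\le e^{km_1}$. Moreover
\[\E(\nu_1\times\nu_2)\{\Psi<e^t\}=W^{-1}\E_{\rho_1\times\rho_2}\Psi^k1_{\{\Psi<e^t\}}\le e^{-kt}.\]
For some $\mathbf y$ each of these three quantities is at most three times the stated bound.
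\end{proof}

\begin{lemma}\label{lem.unb}
Suppose that $a_i\le e^L$ and $|\E_{y\sim\beta}a_i(x,y)-1|\le10^{-3}$ for all $x$, and that $(\rho_1\times\rho_2)\{\Psi\le1/2\}\ge e^{-2L}$. Then there are $i\in\{1,2\}$ and a measure $\nu\le e^{50L^2}\rho_i$ with
\[\E_{y\sim\beta}(\E_{x\sim\nu}a_i(x,y))^2\ge e^{1/50}.\]
\end{lemma}

\begin{proof}
Put $U_i(x):=a_i(x,\cdot)-1\in L_2(\beta)$ and $p:=4L$. If $\Psi(x_1,x_2)\le1/2$ then $\langle U_1(x_1),U_2(x_2)\rangle\le-0.49$. Hence
\[\langle\E U_1^{\otimes p},\E U_2^{\otimes p}\rangle=\E\langle U_1,U_2\rangle^p\ge e^{-2L}0.49^p\ge4^{-p},\]
and $\|\E U_i^{\otimes p}\|^2\ge4^{-p}$ for some $i$. Let $V:=\langle U_i(x),U_i(x')\rangle$ for independent $x,x'\sim\rho_i$. Every moment $\E V^j=\|\E U_i^{\otimes j}\|^2$ is non-negative, so with $k:=12p$ we have
\[\E(1+V)^k\ge\binom kp4^{-p}\ge3^p\ge e^{k/12}.\]
The kernel $\Psi'(x,x'):=\E_ya_i(x,y)a_i(x',y)$ is within $0.002$ of $1+V$, so its $L_k$-norm is at least $e^{1/12}-0.002\ge e^{2/25}$. Lemma \ref{lem.sift} with $t=1/25$ gives $\nu_1,\nu_2\le e^{50L^2}\rho_i$ with $\E_{\nu_1\times\nu_2}\Psi'\ge e^{1/50}$. By the Cauchy--Schwarz inequality one of them will do.
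\end{proof}

\begin{lemma}\label{lem.level}
Suppose that $g\ge0$, $s>0$ and $\E_\beta g^2\ge e^{4s}$. Then $\beta\{g\ge e^t\}\ge se^{-3t}$ for some $t\ge s$.
\end{lemma}

\begin{proof}
Otherwise $\E_\beta g^2\le e^{2s}+\int_s^\infty2e^{2t}\beta\{g\ge e^t\}dt<e^{2s}+2s\le e^{4s}$.
\end{proof}

In the Croot--Sisask argument each sample carries the same cost. The point of the next proof is that, for an extremal pair, the cost of the $k$th sample decays like $1/k$.

\begin{proposition}\label{prop.ap}
Suppose that $H$ is a finite group, $S\subset H$, $\Lambda_1,\Lambda_2\ge1$, $\eta>0$ and $n\in\mathbb N$. Suppose that $\pi_1,\pi_2,\zeta$ are measures of full support on $H$ with $\E_\zeta\omega\le1/8n$, where
\[\omega(s):=\max_x\max\left\{\left|\log\frac{\pi_1(xs)}{\pi_1(x)}\right|,\left|\log\frac{\pi_2(sx)}{\pi_2(x)}\right|\right\},\]
and that there are measures $P_0\le e^{\eta\Lambda_1}\pi_1$ and $Q_0\le e^{\eta\Lambda_2}\pi_2$ with $P_0*Q_0(S)\ge1-\eta$. Then there are measures $P\le e^{\Lambda_1}\pi_1$, $Q\le e^{\Lambda_2}\pi_2$ and $\xi$ such that $P*Q(S)\ge1-3\eta$,
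\[\KL(\xi\|\zeta)\le2\Lambda_1\Lambda_2(3+\log n)\quad\text{and}\quad\E_{s,s'\sim\xi}\dH(Ps,Ps')^2\le2\Lambda_1\Lambda_2/n.\]
\end{proposition}

\begin{proof}
Choose $P$ and $Q$ to maximise
\[P*Q(S)-\Lambda_1^{-1}\KL(P\|\pi_1)-\Lambda_2^{-1}\KL(Q\|\pi_2).\]
Comparison with $(P_0,Q_0)$ gives $P*Q(S)\ge1-3\eta$. By the case of equality in \eqref{eq.dv},
\[P(x)\propto\pi_1(x)\exp(\Lambda_1\E_{y\sim Q}1_S(xy))\quad\text{and}\quad Q(y)\propto\pi_2(y)\exp(\Lambda_2\E_{x\sim P}1_S(xy)),\]
which gives the upper bounds on $P$ and $Q$. Put
\[\delta(s,s'):=P*Q(S)-\E_{x\sim P,y\sim Q}1_S(xss'^{-1}y).\]
The two formulae show that $\delta$ controls the translates of both measures:
\begin{align}
\KL(Ps\|Ps')&=\E_{x\sim P}\log\frac{P(x)}{P(xss'^{-1})}\le\Lambda_1\delta(s,s')+\omega(s)+\omega(s'),\label{eq.P}\\
\KL(s'^{-1}Q\|s^{-1}Q)&=\E_{y\sim Q}\log\frac{Q(y)}{Q(ss'^{-1}y)}\le\Lambda_2\delta(s,s')+\omega(s)+\omega(s').\label{eq.Q}
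\end{align}

Draw $s\sim\zeta$ and then independent samples $x_1,x_2,\dots$ from $Ps$. Let $\xi_k$ be the law of $s$ given $x_1,\dots,x_k$. Fix $1\le k\le n$, draw $s'\sim\xi_k$ conditionally independently of $s$, and put $\delta_k:=\E\delta(s,s')$. Consider the sampling error
\[f(y):=\frac1k\sum_{i\le k}1_S(x_iy)-\E_{x\sim Ps}1_S(xy).\]
The tuples $(s',x_1,\dots,x_k)$ and $(s,x_1,\dots,x_k)$ have the same law. So the first term of $f$, averaged over $y\sim s'^{-1}Q$, has expectation $P*Q(S)$, and therefore $\delta_k=\E\,\E_{s'^{-1}Q}f$. By \eqref{eq.dv}, Jensen's inequality, \eqref{eq.Q} and Hoeffding's lemma,
\[2\Lambda_2\delta_k\le\E\KL(s'^{-1}Q\|s^{-1}Q)+\log\E\,\E_{s^{-1}Q}e^{2\Lambda_2f}\le\Lambda_2\delta_k+\frac1{4n}+\frac{\Lambda_2^2}{2k}.\]
Thus $\delta_k\le\Lambda_2/2k+1/4n$, and \eqref{eq.P} gives
\begin{equation}\label{eq.rate}
\E\KL(Ps\|Ps')\le\Lambda_1\Lambda_2/k.
\end{equation}
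For $k=0$ the left side is at most $2\Lambda_1\Lambda_2$, since $\delta\le1$. By the chain rule for mutual information and then convexity,
\[\E\KL(\xi_n\|\zeta)=\sum_{k=0}^{n-1}\E\KL(Ps\|P*\xi_k)\le\Lambda_1\Lambda_2(3+\log n).\]
Together with \eqref{eq.hel} and the case $k=n$ of \eqref{eq.rate}, this shows that some value of $\xi_n$ has both the required properties.
\end{proof}

\section{Bohr measures}\label{sec.bohr}

In this section and the next, $N$ is a finite Abelian group. We use smoothed Bohr sets similar to those in \cite{Gre}. Given a set $\Gamma$ of $d$ characters and $w\ge1$, put
\[\|x\|_\Gamma:=\max_{\gamma\in\Gamma}|\gamma(x)-1|\quad\text{and}\quad\beta_{\Gamma,w}(x):=e^{-w\|x\|_\Gamma}/Z(w),\]
where $Z(w)$ is the normalising constant and $\|x\|_\emptyset:=0$.

The arc $\{|z-1|\le2r\}$ of the unit circle is covered by seven arcs of diameter at most $r$. So $\{\|x\|_\Gamma\le2r\}$ is covered by $7^d$ translates of $\{\|x\|_\Gamma\le r\}$. Since $Z(w)=\int_0^\infty e^{-t}|\{\|x\|_\Gamma\le t/w\}|dt$, we get $Z(w/2)\le7^dZ(w)$. Also $Z(1)\ge e^{-2}|N|$. Hence $\beta=\beta_{\Gamma,w}$ satisfies
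\begin{equation}\label{eq.size}
\E_\beta e^{w\|x\|_\Gamma/2}\le7^d,\qquad\E_\beta w\|x\|_\Gamma\le4d,\qquad\max\beta\le e^2(2w)^{3d}/|N|,
\end{equation}
and by the triangle inequality
\begin{equation}\label{eq.lip}
|\log\beta(x+s)-\log\beta(x)|\le w\|s\|_\Gamma.
\end{equation}

Now fix $\Gamma$ with $|\Gamma|\le L^8$ and fix $w_0\ge1$. For $i\ge0$ and a set $\Delta$ of characters write
\[w_i:=R^{2i}w_0,\qquad\beta_i:=\beta_{\Gamma,w_i},\qquad\beta_\Delta:=\beta_{\Gamma\cup\Delta,w_5}.\]
If $i<j$ and $\xi\le e^R\beta_j$, then $\E_\xi e^{w_j\|x\|_\Gamma/2}\le e^{2R}$, so $\E_\xi e^{w_i\|x\|_\Gamma}\le e^{4/R}$ by Jensen's inequality. By \eqref{eq.lip} and Jensen's inequality again,
\begin{equation}\label{eq.conv}
\tfrac12\beta_i\le\beta_i*\xi\le2\beta_i.
\end{equation}
Let $\beta_{i+1}'$ be $\beta_{i+1}$ conditioned on the set $\{w_i\|x\|_\Gamma\le1/L\}$. By \eqref{eq.size} the complement of this set has $\beta_{i+1}$-measure at most $e^{-R}$.

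\begin{lemma}\label{lem.loc}
Suppose that $0\le u\le e^M$ and $T_{\beta_j}u\le e^m$, that $\nu\le e^D\beta_j$ and $\rho$ are measures, and that $\E_{\rho*\beta_{j+1}}(T_\nu u)^k\ge2e^{2kt}$, where $t>0$ and $kM\le R$. Then there are measures $X\le3e^{kM}\rho$ and $Y\le6e^{k(D+m+1)}\beta_{j+1}$ with $X*Y\{T_\nu u<e^t\}\le3e^{-kt}$.
\end{lemma}

\begin{proof}
Replacing $\beta_{j+1}$ by $\beta_{j+1}'$ lowers the expectation by at most $e^{kM-R}\le1$. Apply Lemma \ref{lem.sift} with $(\beta,\rho_1,\rho_2)=(\beta_j,\rho,\beta_{j+1}')$, $a_1(x,y)=u(x+y)$ and $a_2(x,y)=\nu(y-x)/\beta_j(y)$. Here $\Psi(x_1,x_2)=T_\nu u(x_1+x_2)$, and we may take $m_2=0$ and, by \eqref{eq.lip}, $M_2=D+1$.
\end{proof}

The proof of the next lemma is Chang's \cite{Cha}, localised as by Sanders \cite{San12}.

\begin{lemma}\label{lem.chang}
Suppose that $P$ and $\xi$ are measures with $\KL(\xi\|\beta_4)\le I\le L^6$ and $\E_{s,s'\sim\xi}\dH(Ps,Ps')^2\le L^{-4}$. Then there is a set $\Delta$ of at most $32I$ characters with $\|P*\beta_\Delta-P\|_{\ell_1}\le1/L$.
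\end{lemma}

\begin{proof}
Let $\mathcal S:=\{\gamma:|\E_\xi\gamma|\ge1/2\}$. A Riesz product on $\Delta$ is a function $p=\prod_{\gamma\in\Delta}(1+\operatorname{Re}z_\gamma\gamma)$ with all $|z_\gamma|\le1/4$. Let $\Delta\subset\mathcal S$ be maximal such that $\E_{\beta_4}p\le e^{|\Delta|/32}$ for every Riesz product on $\Delta$.

Choose the $z_\gamma$ so that $\E_\xi\operatorname{Re}z_\gamma\gamma\ge1/8$. Since $\log(1+x)\ge x-x^2$ for $|x|\le1/4$, we get $\E_\xi\log p\ge|\Delta|/16$. Then \eqref{eq.dv} gives $|\Delta|\le32I$.

If $\gamma\in\mathcal S\setminus\Delta$, then by maximality there are a Riesz product $p$ on $\Delta$ and $|z|\le1/4$ with $\E_{\beta_4}p(1+\operatorname{Re}z\gamma)>e^{1/32}\E_{\beta_4}p$. So the measure $\sigma\propto p\beta_4$ has $|\E_\sigma\gamma|\ge1/8$. Translation by $s$ changes $\log\sigma$ by at most $(w_4+|\Delta|)\|s\|_{\Gamma\cup\Delta}$, and $|\Delta|\le w_4$. Hence
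\[|\gamma(s)-1|\le8\|\sigma s-\sigma\|_{\ell_1}\le32w_4\|s\|_{\Gamma\cup\Delta}.\]
The resulting bound on $|\gamma(s)-1|$ is trivial for $\gamma\in\Delta$.

By Parseval's theorem applied to $\sqrt P$, there is a measure $\varpi$ on the characters with $\dH(Ps,Ps')^2=\E_{\gamma\sim\varpi}|\gamma(s)-\gamma(s')|^2$. For $\gamma\notin\mathcal S$ we have $\E_{s,s'\sim\xi}|\gamma(s)-\gamma(s')|^2\ge3/2$, so $\varpi(\mathcal S^c)\le L^{-4}$. Therefore
\[\|Ps-P\|_{\ell_1}\le2\dH(Ps,P)\le4L^{-2}+64w_4\|s\|_{\Gamma\cup\Delta}.\]
Average over $s\sim\beta_\Delta$ and use \eqref{eq.size}.
\end{proof}

\section{The iteration lemmas}

We keep the notation of \S\ref{sec.bohr}. Say that $u:N\to[0,\infty)$ has a \textbf{$(q,D)$-peak of height $t$} if $t\ge1/q$ and there is a measure $\nu\le e^D\beta_1$ with
\[\beta_0\{T_\nu u\ge e^t\}\ge e^{-qt}.\]
In particular $\max u\ge e^t$. The next lemma says that either a peak can be made much higher, or it survives smoothing by a Bohr measure. The number of frequencies needed is only linear in $\log\max u$.

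\begin{lemma}\label{lem.round}
Suppose that $q\ge10$ and $K\ge q^2$ are constants, $1\le M\le L$ and $L^2\le D\le L^4$. Suppose that $0\le u\le e^M$, $T_{\beta_0}u\le2$, and $u$ has a $(q,D)$-peak of height $t$. Then
\begin{enumerate}
\item either $u$ has a $(q,20qD)$-peak of height at least $Kt$;
\item or there is a set $\Delta$ of $O_{q,K}(DM\log L)$ characters such that $T_{\beta_\Delta}u$ has a $(q',20qD)$-peak, where $q'\ge q$ depends only on $q$ and $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $1/q\le t\le L$. Let $\nu$ witness the peak, and let $\tau$ be $\beta_0$ conditioned on $\{T_\nu u\ge e^t\}$. Then $\tau\le e^{qt}\beta_0$ and $\E_\nu T_\tau u=\E_\tau T_\nu u\ge e^t$. Put $k:=\lceil4D/t\rceil\le5D/t$. By \eqref{eq.conv} and Jensen's inequality,
\[\E_{\beta_2*\beta_1}(T_\tau u)^k\ge\tfrac12e^{kt-D}\ge2e^{kt/2}.\]
Apply Lemma \ref{lem.loc} to $u$ and $\tau$, with $j=0$, $\rho=\beta_2$ and $t/4$ in place of $t$. We get measures
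\[X\le e^{6DM/t}\beta_2\quad\text{and}\quad Y\le e^{16qD}\beta_1\]
such that $g:=T_Yu$ has $\E_\tau T_Xg=\E_{X*Y}T_\tau u\ge(1-3e^{-D})e^{t/4}\ge e^{t/5}$.

If $\E_{\beta_0}g^2\ge e^{4Kt}$ then Lemma \ref{lem.level} puts us in the first case, since $Kt\ge1$. Suppose not, and let $v:=\min\{g,e^{6Kt}\}$, so that $\E_{\beta_0}(g-v)\le e^{-2Kt}$. By \eqref{eq.conv} we have $\tau*X\le2e^{qt}\beta_0$, and so
\[\E_\tau T_X(g-v)\le2e^{-Kt}\le2e^{-q}\le1/30q\le e^{t/5}-e^{t/6}.\]
Thus $\E_\tau T_Xv\ge e^{t/6}$.

We now sift again, with a bounded exponent. Put $\eta:=1/1000q$. If the integer $l$ is large enough in terms of $q$, then $3e^{-lt/16}\le\eta$ and
\[\E_{\beta_0*\beta_3}(T_Xv)^l\ge\tfrac12e^{lt/6-qt}\ge2e^{lt/8}.\]
Apply Lemma \ref{lem.loc} to $v$ and $X$, with $j=2$, $\rho=\beta_0$, exponent $l$, and $6Kt$ in place of both $M$ and $m$. Writing $S:=\{T_Xv\ge e^{t/16}\}$, we get measures
\[P_0\le3e^{6lKt}\beta_0\quad\text{and}\quad Q_0\le6e^{l(6DM/t+6Kt+1)}\beta_3\]
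with $P_0*Q_0(S)\ge1-\eta$.

Since $t^2\le D$, Proposition \ref{prop.ap} applies with $(\pi_1,\pi_2,\zeta)=(\beta_0,\beta_3,\beta_4)$, $n=R$ and
\[\Lambda_1=Ct,\qquad\Lambda_2=CDM/t\]
for a suitable $C=C(q,K)$. Indeed $\omega(s)\le w_3\|s\|_\Gamma$, which has $\beta_4$-mean at most $4L^8/R^2\le 1/8R$. As $\Lambda_1\Lambda_2=C^2DM\le C^2L^5$, we may feed the output into Lemma \ref{lem.chang}. We get measures $P\le e^{\Lambda_1}\beta_0$ and $Q\le e^{\Lambda_2}\beta_3$, and a set $\Delta$ of $O_{q,K}(DM\log L)$ characters, with
\[P*\beta_\Delta*Q(S)\ge1-4\eta.\]

By Markov's inequality the set where $T_QT_{\beta_\Delta}1_S\ge1-8\eta$ has $P$-measure at least $1/2$. Its $\beta_0$-measure is therefore at least $e^{-Ct}/2\ge e^{-(C+q)t}$. On this set
\[T_{Y*X*Q}(T_{\beta_\Delta}u)\ge T_QT_{\beta_\Delta}T_Xv\ge(1-8\eta)e^{t/16}\ge e^{t/32}.\]
Finally $Y*X*Q\le4e^{16qD}\beta_1$ by \eqref{eq.conv}. We are in the second case with $q'=32(C+q)$.
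\end{proof}

If smoothing lowers the maximum of $u$ a great deal, then the next application of the lemma is much cheaper. If it does not, then we have a large density increment to set against the cost.

\begin{proposition}\label{prop.inc}
For every $\kappa\in(0,1/10]$ there is $\epsilon\in(0,10^{-4}]$ with the following property. Suppose that $0\le a\le e^L$, $T_{\beta_0}a\le2$, and $\E_{\beta_0}(T_\nu a)^2\ge e^{1/50}$ for some measure $\nu\le e^{60L^2}\beta_1$. Then there is a set $\Delta$ of characters with
\[\max T_{\beta_\Delta}a>\exp(\epsilon+L^{-2-3\kappa}|\Delta|).\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem.level} with $s=1/200$, the function $u_0:=a$ has a $(q_0,60L^2)$-peak, where $q_0:=2000$. Put $J:=\lceil2/\kappa\rceil+1$.

Suppose that $j<J$ and that $u_j$, an average of translates of $a$, has a peak with first parameter $q_j$. Apply Lemma \ref{lem.round} with $K=(20q_j)^{4J/\kappa}$ and $M=M_j:=\max\{1,\log\max u_j\}$ until its second case occurs. This produces a set $\Delta_j$ and a function $u_{j+1}:=T_{\beta_{\Delta_j}}u_j$ having a peak with first parameter $q_{j+1}$, which depends only on $j$ and $\kappa$.

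Heights lie between $1/q_j$ and $L$, so the first case occurs at most $\log(q_jL)/\log K$ times. In passing from $u_j$ to $u_{j+1}$ the parameter $D$ is therefore multiplied by at most $20q_j(q_jL)^{\kappa/4J}\le L^{\kappa/2J}$. Hence $D\le L^{2+\kappa}$ throughout, which justifies each use of the lemma, and $|\Delta_j|\le L^{2+2\kappa}M_j$.

Take $\epsilon:=\min\{10^{-4},1/2q_J\}$ and suppose that the conclusion fails. Since $u_{j+1}$ is an average of translates of $T_{\beta_{\Delta_j}}a$, we have
\[\log\max u_{j+1}\le\epsilon+L^{-\kappa}M_j.\]
So $M_{j+1}\le\max\{1,2L^{-\kappa}M_j\}$, and $M_0\le L$ gives $M_{J-1}=1$. But then $\log\max u_J\le\epsilon+L^{-\kappa}<1/q_J$, contradicting the fact that $u_J$ has a peak.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.tw}]
We may suppose that $\kappa\le1/10$. Let $\epsilon$ be as in Proposition \ref{prop.inc} and put $\lambda:=L^{-2-3\kappa}$. The map $\psi:=1+\phi$ is injective on $A$, since $\psi y=\psi y'$ makes $(y',y,y')$ a solution. Hence $|\ker\psi|\le e^L$. Put $\theta_1:=\phi^{-1}\psi$ and $\theta_2:=\psi$. For all $u,v_1,v_2\in N$ the triple
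\begin{equation}\label{eq.pattern}
(u+\theta_1v_1,\ u+v_1+v_2,\ u+\theta_2v_2)
\end{equation}
is a solution, and so is its image under any map $u\mapsto y+\theta u$ with $\theta$ an endomorphism commuting with $\phi$.

For a set $\Delta$ of characters write $\Delta^{[j]}:=\{\gamma\circ\phi^i:\gamma\in\Delta,|i|\le j\}$. A \textbf{cell of type $(j,n)$} is the law of $y+\theta u$ for $u\sim\beta_{\Gamma_*,w_*}$, where $y\in N$, the map $\theta$ is a product of at most $j$ factors from $\{\theta_1,\theta_2\}$, $w_*\le R^{12j}$ is a positive integer, and $\Gamma_*\subset\Delta^{[j]}$ for some $\Delta$ of size at most $n$. Choose a cell $\mu$ and a type for it to maximise
\[\log\mu(A)-\epsilon j-\lambda n.\]
Since $\mu_N$ has type $(0,0)$, we have $\alpha:=\mu(A)\ge e^{-L}$, $j\le L/\epsilon$ and $n\le L/\lambda$. Put $B:=\{u:y+\theta u\in A\}$, and use the notation of \S\ref{sec.bohr} with $\Gamma:=\Gamma_*^{[1]}$ and $w_0:=R^2w_*$. Note that $|\Gamma|\le\min\{m,2j+3\}n\le L^5$.

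As in Bourgain's argument \cite{Bou}, we find a point near which $B$ has the right density in three ways. Let
\[f_i(u):=\E_{v\sim\beta_0}1_B(u+\theta_iv)\quad(i=1,2),\qquad f_3(u):=\E_{v\sim\beta_1*\beta_1}1_B(u+v).\]
Each value of each $f_i$ is an average of densities of $A$ on cells of type $(j+1,n)$, so $f_i\le e^\epsilon\alpha$. Since $\|\theta_iv\|_{\Gamma_*}\le2\|v\|_\Gamma$, \eqref{eq.lip} and \eqref{eq.size} show that each $f_i$ has $\beta_{\Gamma_*,w_*}$-mean at least $(1-1/R)\alpha$. Choose $u$ with $f_1(u)+f_2(u)+f_3(u)\ge3(1-1/R)\alpha$. Then $f_i(u)\ge(1-3\epsilon)\alpha$ for all $i$.

For $i=1,2$ put $b_i(v):=\alpha^{-1}1_B(u+\theta_iv)$. By maximality, $T_{\beta_0}b_i\le e^\epsilon$ and
\begin{equation}\label{eq.spread}
T_{\beta_\Delta}b_i\le\exp(\epsilon+\lambda|\Delta|)\quad\text{for every }\Delta.
\end{equation}
By \eqref{eq.lip} we also have $T_{\beta_0}b_i\ge e^{-1/L}(1-3\epsilon)$ on the support of $\beta_1'$. Consider
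\[\Psi(x_1,x_2):=\E_{v\sim\beta_0}b_1(x_1+v)b_2(x_2-v).\]
For independent $x_1,x_2\sim\beta_1'$, the event $u+x_1+x_2\in B$ has probability at least $f_3(u)-2e^{-R}\ge e^{-2L}$. On this event each $v$ contributing to $\Psi$ gives a solution in $A$ by \eqref{eq.pattern}. That solution is trivial, so $\theta\psi(x_2-v)=\theta(x_1+x_2)$. This confines $v$ to a coset of $\ker\theta\psi$, which has size at most $e^{(j+1)L}$. By \eqref{eq.size},
\[\Psi(x_1,x_2)\le e^{(j+3)L+2}(2w_0)^{3|\Gamma|}/|N|.\]

Suppose that the right side is at most $1/2$. By Lemma \ref{lem.unb} and the symmetry of $\beta_0$, one of $b_1,b_2$ then satisfies the hypotheses of Proposition \ref{prop.inc}. This contradicts \eqref{eq.spread}. Hence
\[\log|N|=O((j+1)(L+|\Gamma|\log L))=O_\kappa(\min\{m,L\}L^{4+3\kappa}\log L),\]
and the theorem follows since $\kappa$ is arbitrary.
\end{proof}

\section{Proof of the main result}\label{sec.main}

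From now on $A\subset G$ is solution-free and has density at least $e^{-L}$. Distinct elements of $A$ have distinct squares, since $x^2=y^2$ makes $(x,y,x)$ a solution.

A group is \textbf{$D$-quasirandom} if it has no non-trivial complex representation of dimension less than $D$. A \textbf{matching} in a group is a family of triples $(r_i,s_i,t_i)$ such that $r_is_j=t_k$ exactly when $i=j=k$. If $U$ is a subgroup and $h\in G$, then
\begin{equation}\label{eq.match}
\{(y^h,y,y^hy):y\in U,\ hy\in A\}\text{ is a matching.}
\end{equation}

Write $F=\prod_pO_p(G)$ for the Fitting subgroup of $G$, and $E$ for the product of its components (its quasisimple subnormal subgroups). Distinct components commute, and $C_G(FE)=Z(F)$; see \cite[\S31]{Asc}. We quote the following results.

\begin{enumerate}
\item[(A)] \cite[Theorem 3.3]{Gow} If $H$ is $D$-quasirandom and $U,V,W\subset H$ have $|U||V||W|>|H|^3/D$, then $UV$ meets $W$. In particular $U^3=H$ whenever $|U|>D^{-1/3}|H|$.

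\item[(B)] \cite[Proposition 2.10 and Theorem 3.11]{BCCGU} Suppose that $|H|=p^n$, that $\Phi(H)$ is central and elementary Abelian, and that $H$ has exponent $p$ if $p$ is odd. Then every matching in $H$ has size at most $3e^{-n/36}|H|$. (The Jennings series has length at most $2$, so the parameter $\delta_H$ there is at least $n/2$.)

\item[(C)] \cite[Theorems 5.1.4 and 5.3.11]{Gor} Every $p$-group $P$ has a characteristic subgroup $C$ such that $C/Z(C)$ is elementary Abelian, $[P,C]\le Z(C)=C_P(C)$, and every non-trivial $p'$-automorphism of $P$ acts non-trivially on $C/\Phi(C)$.

\item[(D)] \cite[Theorem A]{Col} Suppose that $X\le\mathrm{GL}_n(\mathbb F_p)$, $n\ge71$ and $O_p(X)=1$. Let $E_p(X)$ be the product of the components of $X$ of Lie type in characteristic $p$. Then $X$ has an Abelian normal subgroup $N$ with $|X:NE_p(X)|\le(n+2)!$.

\item[(E)] Let $\Sigma$ be quasisimple, $\bar\Sigma:=\Sigma/Z(\Sigma)$, and let $D$ be the least dimension of a non-trivial complex representation of $\Sigma$. By the classification, $\bar\Sigma$ is $2$-generated \cite{AG} and has order divisible by $3$ or $5$. Moreover either $\log|\bar\Sigma|=O(\log^2D)$, or else $\bar\Sigma$ is alternating of degree $r\ge9$, $|Z(\Sigma)|\le2$ and $D\ge r-1$; see \cite{LS} and \cite[Chapter 5]{KL}.
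\end{enumerate}

We need two more tools. The first deals with Abelian subgroups that are nearly normalised.

\begin{lemma}\label{lem.chain}
Suppose that $c\in E$ has prime order $p\le5$ and $m\ge0$. Let $\Omega_m(c)$ be the set of $h\in G$ for which $c,c^h,\dots,c^{h^m}$ generate an elementary Abelian group of order $p^{m+1}$. Then for every $g\in G$,
\[|A\cap gE\cap\Omega_m(c)|\le15e^{-m/36}|E|.\]
\end{lemma}

\begin{proof}
For $h\in\Omega_m(c)$ put $U:=\langle c^{h^i}:0\le i<m\rangle$ and $U^+:=\langle U,c^{h^m}\rangle$. If $y\in U$ then by induction $c^{(hy)^i}=c^{h^i}$ for $i\le m$. So $gE\cap\Omega_m(c)$ is partitioned by cosets of the form $hU$. The matching \eqref{eq.match} lies in $U^+$, so (B) gives $|A\cap hU|\le3pe^{-m/36}|U|$.
\end{proof}

The second deals with products of perfect groups, where no Bohr measures are needed.

\begin{proposition}\label{prop.perf}
Suppose that $H_1,\dots,H_k$ are non-trivial, pairwise commuting subgroups of $G$, each normalised by $g$, and that $H_i$ is $D_i$-quasirandom with $D_i\ge2$. Suppose that $A$ has density at least $e^{-L}$ in $gH_1\cdots H_k$. Then $\log D_i=O(L)$ for all $i$, and $\sum_i\log D_i=O(L^4\log^2L)$.
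\end{proposition}

\begin{proof}
Every element $h$ of $gH_1\cdots H_k$ normalises every $H_i$. For the first claim choose such an $h$ with $|A\cap hH_i|\ge e^{-L}|H_i|$. Since $D_i\le|H_i|$ we may assume that $A\cap hH_i$ has at least two elements. Split it into parts $hU$ and $hV$ of size at least $e^{-L}|H_i|/3$. Then $U^hU$ misses $\{y^hy:y\in V\}$, a set of size $|V|$. By (A), $D_i\le27e^{3L}$.

For the second claim we may assume $k\le L^5$, since otherwise $L^5$ of the groups and a suitable coset would already give a counterexample. Write $N_I$ for the product in $G$ of the $H_i$ with $i\in I$. Choose $I$ and $h\in gH_1\cdots H_k$ to maximise
\[\log\mu_{hN_I}(A)-(L^3\log^2L)^{-1}\sum_{i\notin I}\log D_i.\]
Then $\alpha:=\mu_{hN_I}(A)\ge e^{-L}$ and $\sum_{i\notin I}\log D_i\le L^4\log^2L$. Let $H$ be the external direct product of the $H_i$ with $i\in I$, and let $x\mapsto\bar x$ be the natural map onto $N_I$. Its kernel is central, so $|N_I|\ge\prod_I|H_i/Z(H_i)|\ge\prod_ID_i$. It is therefore enough to derive a contradiction from $|N_I|\ge2e^{2L}$.

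On $H$ put $b_1(x):=\alpha^{-1}1_A(h\bar x)$ and $b_2(x):=\alpha^{-1}1_A(\bar x^{-1}h)$; both have mean $1$. With probability $\alpha$ the element $h\bar x_1\bar x_2^{-1}h$ is the square of an element of $A\cap hN_I$. In that case $\E_yb_1(x_1y)b_2(x_2y)\le\alpha^{-2}/|N_I|\le1/2$. By Lemma \ref{lem.unb} there are $b\in\{b_1,b_2\}$ and $\nu\le e^{50L^2}\mu_H$ such that $f(y):=\E_{x\sim\nu}b(xy)$ has $\E f^2\ge e^{1/50}$. Now
\[f(x_1x_2)=\E_{y\in H}|H|\nu(yx_1^{-1})b(yx_2).\]
Put $\eta:=10^{-4}$ and $S:=\{f\ge e^{1/200}\}$. Lemma \ref{lem.sift}, with $t=1/200$ and a large constant exponent, gives $P_0\le e^{O(L^2)}\mu_H$ and $Q_0\le e^{O(L)}\mu_H$ with $P_0*Q_0(S)\ge1-\eta$. Apply Proposition \ref{prop.ap} with $\pi_1=\pi_2=\zeta=\mu_H$ and $n=L^{20}$. We get $P,Q,\xi$ with
\[P*Q(S)\ge1-3\eta,\quad\KL(\xi\|\mu_H)=O(L^3\log L),\quad\E_{s,s'\sim\xi}\dH(Ps,Ps')^2\le L^{-16}.\]
Some translate of the symmetric set $B:=\{s:\dH(Ps,P)\le L^{-7}\}$ thus has $\xi$-measure at least $1/2$. Applying \eqref{eq.dv} to $\log(|H|/|B|)$ times its indicator gives $\log(|H|/|B|)=O(L^3\log L)$.

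Let $U_i$ be the set of $i$th coordinates of those elements of $B^2$ whose earlier coordinates are all trivial. Define $V_i$ in the same way using later coordinates. Once the earlier coordinates of an element of $B$ are fixed, its $i$th coordinate lies in a translate of $U_i$. So $|B|\le\prod|U_i|$, and likewise $|B|\le\prod|V_i|$. Let $J$ be the set of $i\in I$ with $\min\{|U_i|,|V_i|\}\le D_i^{-1/3}|H_i|$. Then
\[\sum_{i\in J}\log D_i\le6\log(|H|/|B|)=O(L^3\log L).\]

Suppose that $i\in I\setminus J$. By (A), $U_i^3=V_i^3=H_i$. Taking commutators of the corresponding elements of $B^6$, we see that $B^{24}$ contains $[x,y]$ for all $x,y\in H_i$. By Schur's lemma, the average of $[x,y]$ acts on an irreducible representation of $H_i$ of dimension $d$ as the scalar $d^{-2}$, and $d\ge2$ unless the representation is trivial. So $\sqrt P$ is within $32L^{-7}$ of an $H_i$-invariant function, and $\dH(Ps,P)\le64L^{-7}$ for all $s\in H_i$.

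It follows that $\dH(Ps,P)\le64L^{-2}$ for all $s$ in the normal subgroup $H_*:=\prod_{I\setminus J}H_i$. Hence
\[\E_{P*\mu_{H_*}*Q}f\ge(1-4\eta)e^{1/200}\ge e^{1/400}.\]
The left side is an average of means of $b$ over cosets of $H_*$. So $A$ has density at least $e^{1/400}\alpha$ on a coset of $N_{I\setminus J}$ in $hN_I$, contradicting the choice of $I$ and $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Put $G_1:=C_G(E)$. It is enough to show that, for every $\kappa>0$, each of $\log|F|$, $\log|G:G_1|$ and $\log|G_1:F|$ is $O_\kappa(L^{6+2\kappa})$.

\emph{The Fitting subgroup.} For each prime $p$ dividing $|F|$ let $C_p\le O_p(G)$ be as in (C), and put $Z_p:=Z(C_p)$ and $|C_p:\Phi(C_p)|=p^{d_p}$. The group $Z:=\prod Z_p$ is Abelian and normal, and $A$ has density at least $e^{-L}$ on one of its cosets. By Theorem \ref{thm.tw},
\begin{equation}\label{eq.Z}
\sum_{p\mid|F|}\log p\le\log|Z|=O_\kappa(L^{5+\kappa}).
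\end{equation}

The commutator subgroup of $C_p$ is central of exponent dividing $p$. So the map $x\mapsto x^p$ (or $x\mapsto x^4$ if $p=2$) is a homomorphism from $C_p$ to $\Phi(C_p)$. Its kernel is normal in $G$, has order at least $p^{d_p}$, and satisfies the hypotheses of (B). By \eqref{eq.match} we get $e^{-L}\le3e^{-d_p/36}$, so $d_p\le n:=40L$. An element of $O_p(G)$ is determined modulo $Z_p$ by its commutators with $d_p$ generators of $C_p$, and these lie in $Z_p$. Hence $|F|\le|Z|^{n+1}$, as required.

\emph{The components.} Choose $g$ such that $A$ has density at least $e^{-L}$ in $gE$. Consider an orbit of $\langle g\rangle$ on the components, of size $j$, and let $\Sigma$ be a member of it, with $\bar\Sigma$ and $D$ as in (E). The product of the orbit is $D$-quasirandom and normalised by $g$. By Proposition \ref{prop.perf}, $\log D=O(L)$, and the sum of $\log D$ over all orbits is $O(L^4\log^2L)$. We claim that
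\begin{equation}\label{eq.orbit}
j\log|\bar\Sigma|=O(L^2\log D).
\end{equation}

For odd $p$, a group whose elements of order $p$ are all central has a normal $p$-complement \cite[IV.5.5]{Hup}. So $\Sigma$ has a non-central element $c$ of order $3$ or $5$. For $h\in gE$ the conjugates $c,c^h,\dots,c^{h^{j-1}}$ lie in distinct components, so $gE\subset\Omega_{j-1}(c)$. Lemma \ref{lem.chain} gives $j=O(L)$. This proves \eqref{eq.orbit} in the first case of (E).

In the second case $r=e^{O(L)}$. Choose $m=O(L)$ with $15r^3e^{-m/36}\le e^{-L}/2$, and put $s:=\lceil(m+1)/j\rceil$. For $h\in gE$, the element $h^j$ acts on $\bar\Sigma$ as a permutation $\sigma(h)\in S_r$. If $y\in\Sigma$ then $(hy)^j=h^jy^{h^{j-1}}\cdots y^hy$, so $\sigma(hy)$ is $\sigma(h)$ times the image of $y$. Thus $\sigma$ maps each coset $h\Sigma$ uniformly onto a coset of the alternating group.

Every $3$-cycle has a unique lift of order $3$ to $\Sigma$, and the lifts of disjoint $3$-cycles commute. Suppose that a point $x$ lies in a cycle of $\sigma=\sigma(h)$ of length at least $3s$, and let $c$ be the lift of $(x,x\sigma^s,x\sigma^{2s})$. Any two of the elements $c^{h^i}$ with $0\le i<js$ lie in distinct components or lift disjoint $3$-cycles in the same component. So $h\in\Omega_m(c)$.

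There are at most $r^3$ choices of $c$. By Lemma \ref{lem.chain}, then, at least a proportion $e^{-L}/2$ of $h\in gE$ are such that $\sigma(h)$ has no cycle of length at least $3s$, and so has at least $r/3s$ cycles. The mean over $S_r$ of $2$ to the number of cycles is $r+1$, so this proportion is at most $2(r+1)2^{-r/3s}$. Hence $r=O(Ls)$ and $jr=O(L^2)$. Since $\log|\bar\Sigma|\le r\log r$, this proves \eqref{eq.orbit}.

Summing over orbits gives $\log|E/Z(E)|=O(L^6\log^2L)$, which also bounds the number $k$ of components. As $E$ is perfect, $G/G_1$ embeds in $\operatorname{Aut}(E/Z(E))$. By $2$-generation this has order at most $k!\,|E/Z(E)|^2$. So $\log|G:G_1|=O(L^6\log^3L)$.

\emph{The action on the Fitting subgroup.} For $p$ dividing $|F|$, let $V_p$ be the direct sum of the $G$-composition factors of $C_p/\Phi(C_p)$, and let $X_p$ be the group induced on it by $G_1$. Then $X_p$ embeds in $\mathrm{GL}_n(\mathbb F_p)$, and $O_p(X_p)=1$ by Clifford's theorem. By (C), a subgroup acting trivially on $V_p$ acts on $O_p(G)$ as a $p$-group.

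Let $G_2$ be the kernel of $G_1\to\prod X_p$. Then $G_2/C_{G_2}(F)$ is nilpotent, and $C_{G_2}(F)\le Z(F)$ has a $G_2$-central series. So $G_2$ is nilpotent and lies in $F$. It remains to bound $\sum_p\log|X_p|$.

We always have $\log|X_p|\le n^2\log p$, so the primes $p\le L^2$ contribute $O(L^5)$. An Abelian normal subgroup of $X_p$ is a $p'$-group. It spans a commutative semisimple algebra of endomorphisms of $V_p$, and so has order at most $p^n$. By (D) and \eqref{eq.Z}, the primes with $E_p(X_p)=1$ contribute $O_\kappa(L^{6+\kappa}\log L)$. Let $\mathcal P$ be the set of remaining primes. We shall be done once we show that
\begin{equation}\label{eq.last}
\sum_{p\in\mathcal P}\log p=O(L^4\log^2L).
\end{equation}

For $p\in\mathcal P$ let $H_p$ be minimal among the normal subgroups of $G$ that lie in $G_1$ and have image $E_p(X_p)$ in $X_p$. Every simple quotient of $H_p$ is of Lie type in characteristic $p$. Indeed, for any other simple group $S$, the intersection of the kernels of all surjections $H_p\to S$ is normal in $G$ and still maps onto $E_p(X_p)$. In particular $H_p$ is perfect.

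We claim that a non-trivial representation of $H_p$ over an algebraically closed field of characteristic other than $p$ has dimension $d\ge(p-1)/2$. We may suppose that $d<p$. The image $X$ has a simple quotient of Lie type in characteristic $p$. This contains $\mathrm{SL}_2(p)$ or $\mathrm{PSL}_2(p)$, and hence an element $u$ of order $p$ conjugate to $u^b$, where $b$ has order $(p-1)/2$ modulo $p$. Let $W$ be a Sylow $p$-subgroup of the preimage of $\langle u\rangle$ in $X$. By the Frattini argument some $x\in N_X(W)$ induces $u\mapsto u^b$. Since $d<p$, the group $W$ is diagonalisable, and $x$ permutes the at most $d$ characters of $W$ that occur. So the endomorphism $\prod_{i=1}^d(x^i-1)$ of $W$ vanishes. Passing to $\langle u\rangle$, we find $b^i\equiv1\pmod p$ for some $1\le i\le d$, which proves the claim.

Thus $H_p$ is $(p-1)/2$-quasirandom. Since $(p-1)/2>n$, it also acts trivially on $V_\ell$ for every prime $\ell\ne p$, and being perfect it centralises $O_\ell(G)$. For distinct $p,\ell\in\mathcal P$ the group $[H_p,H_\ell]\le H_p\cap H_\ell$ therefore centralises $FE$, and so lies in $Z(F)$. Modulo $O_{p'}(F)$ it is centralised by the perfect group $H_\ell$, so by the three subgroups lemma it lies in $O_{p'}(F)$. It is then centralised by $H_p$, and the same lemma shows that it is trivial.

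The groups $H_p$ are therefore normal and commute in pairs, and $A$ has density at least $e^{-L}$ on some coset of their product. Proposition \ref{prop.perf} gives \eqref{eq.last}, and the theorem follows.
\end{proof}

\end{document}
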